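\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\wh}{\widehat}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Stabilisation distances are unbounded]{Stabilisation distances between closed $4$-manifolds are unbounded}
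\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stabilisation distance between two smooth $4$-manifolds is the least $k$ for which they become diffeomorphic after connected sum with $k$ copies of $S^2\times S^2$. We prove that every positive integer is the stabilisation distance between two homeomorphic, closed, nonorientable $4$-manifolds. For every $k$ we also construct two closed spin $4$-manifolds, at finite distance, that are not even homotopy equivalent after $k$ stabilisations.
\end{abstract}

\maketitle

\section{Introduction}

Manifolds in this article are smooth unless we say otherwise. Put $H:=S^2\times S^2$ and write $kH$ for the connected sum of $k$ copies of $H$. The \emph{stabilisation distance} between compact, connected $4$-manifolds $M_0$ and $M_1$ is
\[
d(M_0,M_1):=\inf\{k\geq 0 \mid M_0\cs kH \text{ is diffeomorphic to } M_1\cs kH\}.
\]

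Homeomorphic, closed, simply connected $4$-manifolds are at finite distance by a theorem of Wall~\cite{Wall}, which Gompf~\cite{Gompf} extended to all compact orientable $4$-manifolds. Homeomorphic nonorientable $4$-manifolds can be at infinite distance~\cite{CS,Kreck84}. A long-standing question asks whether, for closed $4$-manifolds, one stabilisation is enough whenever finitely many are. Our main theorem shows that in this generality no fixed number is enough, even for homeomorphic manifolds.

\begin{theorem}\label{thm:A}
For every $k\geq 1$ there are closed, connected, nonorientable $4$-manifolds $M_0$ and $M_1$ that are homeomorphic and satisfy $d(M_0,M_1)=k$.
\end{theorem}

The examples are stabilisations of $M\cs 11H$ and $M\cs K3$, for a suitable $M$. To show that the distance is finite we use a method similar to one that Orson and Powell~\cite{OP} used to compare embedded spheres. One parametrises the boundaries of two exteriors compatibly with their normal structures, shows that the union is null-bordant, and extends the boundary identification using modified surgery~\cite{Kreck99}. We apply this to the exterior of a loop, and find that a change of boundary parametrisation can be stably traded for a $K3$ summand. The manifold $M$ is designed so that the same change of parametrisation results from exchanging two of its building blocks, $X_0$ and $X_1$. For the lower bound, we use $\Pin^+$ bordism to show, in effect, that a diffeomorphism cannot avoid making this exchange. The blocks are chosen so that the exchange costs many stabilisations. They give a second result, which is of independent interest.

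\begin{theorem}\label{thm:B}
For every $k\geq 0$ there are closed, connected, spin $4$-manifolds $X_0$ and $X_1$ such that $d(X_0,X_1)<\infty$, but $X_0\cs kH$ and $X_1\cs kH$ are not homotopy equivalent.
\end{theorem}

The invariant behind Theorem~\ref{thm:B} is the bundle of positive subspaces of the intersection form on $\pi_2$, over a set of unitary characters. It is an unstable relative of Lusztig's family signature~\cite{Lusztig}. Stabilising the manifold adds a trivial line to this bundle, and Adams periodicity provides stably trivial bundles, of a fixed rank, that survive the addition of many lines.

The closest precedent for Theorem~\ref{thm:A} known to us is Kang's theorem~\cite{Kang} that one stabilisation is not enough for contractible $4$-manifolds with boundary. Lin~\cite{Lin} proved a related result for diffeomorphisms. On the other hand, one stabilisation is enough for many of the standard constructions of closed exotic $4$-manifolds~\cite{BS}. We know of no earlier pair of closed $4$-manifolds, homeomorphic or not, with $1<d<\infty$. Pairs of the form $M\cs 11H$ and $M\cs K3$ were introduced by Kreck~\cite{Kreck84}, and Kasprowski and Powell~\cite{KP} studied when they are stably diffeomorphic. That a Gluck twist can change the smooth structure of a nonorientable $4$-manifold was discovered by Akbulut~\cite{Akbulut}.

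Theorem~\ref{thm:B} should be set against the topological cancellation theorems. Closed, oriented, stably homeomorphic $4$-manifolds with equal Euler characteristics become homeomorphic after one stabilisation if their fundamental group is finite, by Hambleton and Kreck~\cite{HK}. For polycyclic-by-finite groups, Crowley and Sixt~\cite{CrS} gave a bound in terms of the Hirsch length. Theorem~\ref{thm:B} shows that no bound is valid for all groups. Stably diffeomorphic $4$-manifolds with equal Euler characteristics that are not homotopy equivalent, which is the case $k=0$, appear in~\cite{KS,CCP,HN}.

Our fundamental groups are infinite and depend on $k$, and Theorem~\ref{thm:A} uses nonorientability in an essential way. We do not settle whether one stabilisation is enough for closed $4$-manifolds that are both homeomorphic and orientable. In particular, we do not settle the simply connected case.

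\subsection*{Organisation}
Section~\ref{sec:elements} collects what we need about modified surgery and $\Pin^+$ bordism. Section~\ref{sec:bundles} introduces the positive bundle. In Section~\ref{sec:blocks} we construct $X_0$ and $X_1$ and prove Theorem~\ref{thm:B}. The modified surgery argument is in Section~\ref{sec:exteriors}, and in Section~\ref{sec:proof} we assemble the pieces to prove Theorem~\ref{thm:A}.

\section{Elements of modified surgery and $\Pin^+$ bordism}\label{sec:elements}

We need modified surgery for only one normal $1$-type. Let $\mu$ be the real line bundle over $T^2=S^1\times S^1$ that is nontrivial on the second circle and trivial on the first. A \emph{$B$-structure} on a manifold $N$ is a map $c\colon N\to T^2$ together with a spin structure on $TN\oplus c^*\mu$. Since $\mu\oplus\mu$ is trivial, this amounts to a normal structure for a fibration $B\to BO$ with $B\simeq T^2\times B\Spin$. Write $\Omega_4(B)$ for the bordism group. As $\pi_2(B)=0$, a $B$-structure on a connected manifold is a normal $1$-smoothing exactly when $c$ is an isomorphism on $\pi_1$.

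\begin{theorem}[{\cite[Theorem~2]{Kreck99}}]\label{thm:kreck}
Let $W_0$ and $W_1$ be compact, connected $4$-manifolds with equal Euler characteristics and with normal $1$-smoothings in $B$. Let $f\colon\partial W_0\to\partial W_1$ be a diffeomorphism compatible with the $B$-structures. If $W_0\cup_f -W_1$ is zero in $\Omega_4(B)$, then $f$ extends to a diffeomorphism $W_0\cs jH\to W_1\cs jH$ for some $j$.
\end{theorem}

A manifold $N$ admits a tangential $\Pin^+$ structure if and only if $w_2(N)=0$, and these structures then form a torsor over $H^1(N;\Z/2)$. On an oriented manifold they correspond to spin structures. A manifold with a $B$-structure has $w_2=0$. By~\cite[\S5]{KT}, we have $\Omega_4^{\Pin^+}\cong\Z/16$, and $[K3]$ is the element of order two. In particular, a closed spin $4$-manifold $N$ represents $(\sigma(N)/16)[K3]$. We also write $[K3]\in\Omega_4(B)$ for the class of $K3$ with a constant map to $T^2$. Moving the image point around the second circle shows that $2[K3]=0$ here too.

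The \emph{Lie structure} on a torus is the spin or $\Pin^+$ structure given by a translation-invariant framing. The following computation goes back to~\cite{CS}.

\begin{lemma}\label{lem:torusbundle}
Let $N$ be the mapping torus of an orientation reversing linear automorphism of $T^3$, with a $\Pin^+$ structure $s$. Then $[N,s]=[K3]$ if $s$ restricts to the Lie structure on a fibre, and $[N,s]=0$ otherwise. The same holds in $\Omega_4(B)$, for a $B$-structure in which $c$ is the bundle projection to $\{1\}\times S^1$.
\end{lemma}

\begin{proof}
The fibre bounds a compact spin $4$-manifold $U$. We have $\sigma(U)\equiv 8 \bmod 16$ for the Lie structure, and $\sigma(U)\equiv 0\bmod 16$ for the other seven structures~\cite[Chapter~V]{Kirby}. Attach $U\times[-\varepsilon,\varepsilon]$ to $N\times[0,1]$ along a neighbourhood of a fibre in $N\times\{1\}$. This gives a bordism, in either theory, from $N$ to the spin manifold $U\cup (T^3\times[0,1])\cup U$, on which $c$ is null-homotopic. Since the monodromy reverses orientation, the two copies of $U$ appear with the same orientation. So the signature is $2\sigma(U)$, and the class is $(\sigma(U)/8)[K3]$.
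\end{proof}

A \emph{framed loop} in a $4$-manifold $N$ is an embedding $e\colon S^1\times D^3\to N$. We use the same letter for its class in $\pi_1(N)$ or $H_1(N)$. Let $S^1$ act on $D^3$ by rotation about an axis, and define the \emph{twist} of $e$ by $e^\tau(\theta,v):=e(\theta,\theta\cdot v)$. Twisting twice gives an embedding isotopic to $e$. For a $\Pin^+$ structure $s$, define $s(e)\in\Z/2$ to be $1$ if $e^*s$ is induced by the product framing of $S^1\times D^3$, and $0$ otherwise. Then
\[
s(e^\tau)=s(e)+1,\qquad (s+h)(e)=s(e)+h(e)\quad\text{for } h\in H^1(N;\Z/2).
\]

Let $N_1,\dots,N_q$ be closed, connected $4$-manifolds, and let a finite collection of disjoint framed loops in $\bigsqcup N_v$ be partitioned into pairs $(e,e')$. The \emph{circle sum} $N$ of the \emph{pieces} $N_v$ is obtained by removing the interiors of the framed loops and gluing by the maps $e'\circ e^{-1}$ on the resulting copies of $S^1\times S^2$. Removing loops does not change $\pi_1(N_v)$, so classes in $H^1(N)$ restrict to the pieces. Conversely, by the Mayer--Vietoris sequence, classes in the groups $H^1(N_v)$ that agree on each pair $(e,e')$ come from a class on $N$.

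\begin{lemma}\label{lem:pinsum}
A $\Pin^+$ structure $s$ on a circle sum $N$ determines $\Pin^+$ structures $s_v$ on the pieces, whose values agree on each pair $(e,e')$, and $[N,s]=\sum_v[N_v,s_v]$. Every such collection $(s_v)$ arises from some $s$.
\end{lemma}

\begin{proof}
Attach a copy of $S^1\times D^3\times[0,1]$ to $\bigsqcup N_v\times[0,1]$ for each pair. This gives a bordism from $\bigsqcup N_v$ to $N$, over which $(s_v)$ extends if and only if its values agree on each pair. The bordism is built on $N$ using handles of index $3$ and $4$, so every $\Pin^+$ structure on $N$ extends uniquely over it.
\end{proof}

\section{Positive bundles over the character torus}\label{sec:bundles}

Let $N$ be a closed, connected, oriented $4$-manifold, and let $\lambda$ be the $\Z[\pi_1(N)]$-valued intersection form on $\pi_2(N)$. Call $N$ \emph{admissible} if the quotient of $\pi_2(N)$ by the radical of $\lambda$ is finitely generated over $\Z[\pi_1(N)]$. A \emph{Gram matrix} for $N$ is the matrix $\Lambda$ of $\lambda$ on a finite generating set for this quotient. Evaluation at the points of the torus
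\[
\T(N):=\Hom(H_1(N)/\mathrm{torsion},S^1)
\]
gives a continuous family of Hermitian complex matrices $\Lambda(\chi)$.

\begin{definition}
Let $Z(N)\subseteq\T(N)$ be the set on which the number of positive eigenvalues of $\Lambda(\chi)$ attains its minimum. The \emph{positive bundle} $E(N)\to Z(N)$ has as its fibre at $\chi$ the sum of the positive eigenspaces of $\Lambda(\chi)$.
\end{definition}

The set $Z(N)$ is closed. As the number of positive eigenvalues is constant on it, these eigenvalues are locally bounded away from zero there. So $E(N)$ is a complex vector bundle.

\begin{lemma}\label{lem:invariance}
The set $Z(N)$ and the isomorphism class of $E(N)$ do not depend on the Gram matrix. They are therefore preserved by orientation preserving homotopy equivalences, under the induced isomorphism of character tori.
\end{lemma}

\begin{proof}
If $\Lambda'$ is another Gram matrix, then $\Lambda'=A^*\Lambda A$ for some matrix $A$ over the group ring, and likewise with the roles reversed. So $\Lambda(\chi)$ and $\Lambda'(\chi)$ have equally many positive eigenvalues. The map $A(\chi)$ sends the positive subspace of $\Lambda'(\chi)$ injectively to a subspace on which $\Lambda(\chi)$ is positive definite. Following this by orthogonal projection to the positive subspace of $\Lambda(\chi)$ gives an injective map between bundles of the same rank.
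\end{proof}

Connected sum with a closed, simply connected $4$-manifold $L$ adds a constant block to a Gram matrix. Hence
\begin{equation}\label{eq:stab}
Z(N\cs L)=Z(N),\qquad E(N\cs L)\cong E(N)\oplus\C^{b^+(L)}.
\end{equation}
Circle sums behave in a similar way.

\begin{lemma}\label{lem:gramsum}
Let $N$ be a connected, oriented circle sum of admissible pieces, oriented compatibly with $N$. Suppose that each gluing loop has infinite order in the fundamental group of its piece. Then $N$ is admissible, and the block sum of Gram matrices for the pieces is a Gram matrix for $N$.
\end{lemma}

\begin{proof}
Let $N_v^\circ$ be the exterior of the loops in $N_v$. The map $\pi_2(N_v^\circ)\to\pi_2(N_v)$ is onto by general position. It preserves intersection numbers, so its kernel lies in the radical. The copies of $S^1\times S^2$ are $\pi_1$-injective, so the universal cover $\widetilde N$ is a tree of universal covers of the $N_v^\circ$, glued along copies of $\R\times S^2$. Since $H_1(\R\times S^2)=0$, the group $\pi_2(N)=H_2(\widetilde N)$ is generated by the second homology of these vertex spaces. Classes from distinct vertex spaces have intersection number zero.
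\end{proof}

Here are the bundles that we will realise as positive bundles. It is important that their rank does not grow with the dimension of the base.

\begin{proposition}\label{prop:bundle}
There is an integer $r\geq2$ with the following property. Let $m\geq r$ satisfy $m\equiv r \bmod 4$, and put $n:=2m+1$. Then there is a stably trivial complex vector bundle $\xi\to T^n$ of rank $r$ such that, for every map $\varphi\colon T^n\to T^n$ and every $0\leq \ell\leq m-r$, the bundle $\varphi^*\xi\oplus\C^\ell$ is trivial if and only if $\deg\varphi$ is even.
\end{proposition}

\begin{proof}
Write $\mathcal M^d:=S^{d-1}\cup_2e^d$. For all sufficiently large $d$, Adams~\cite[\S12]{Adams} constructed a map $\mathcal M^{d+8}\to\mathcal M^d$ that is an isomorphism on complex $K$-theory. Fix $r\geq 2$ such that these maps exist for all $d\geq 2r+1$.

The group $[\mathcal M^{2r+1},U]\cong\Z/2$ is generated by the collapse to $S^{2r+1}$ followed by a generator of $\pi_{2r+1}(U)$. The space $U/U(r)$ is $2r$-connected, and $\pi_{2r+1}(U)\to\pi_{2r+1}(U/U(r))\cong\Z$ is multiplication by $\pm r!$ by~\cite{Bott}. Since $r!$ is even, our generator becomes null-homotopic in $U/U(r)$, so it lifts to $U(r)$. Precomposing with Adams maps, we obtain
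\[
g\colon\mathcal M^{2m+1}\to U(r)
\]
that is essential as a map to $U$. Let $\alpha\in\pi_{2m}(U(r))$ be its restriction to the bottom cell. Then $2\alpha=0$. The image of $\alpha$ in $\pi_{2m}(U(m))$ is nonzero. Indeed, otherwise $g$, as a map to $U(m)$, would factor up to homotopy through $S^{2m+1}$. It would then be null-homotopic in $U$, because $\pi_{2m+1}(U(m))$ is finite and $\pi_{2m+1}(U)\cong\Z$.

Let $q\colon T^n\to S^n$ collapse the $(n-1)$-skeleton, and let $\xi$ be the pullback by $q$ of the bundle with clutching function $\alpha$. It is stably trivial since $n$ is odd. By Hopf's degree theorem, $\varphi^*\xi$ is the pullback by $q$ of the bundle with clutching function $(\deg\varphi)\alpha$. This is trivial if $\deg\varphi$ is even, and is $\xi$ if $\deg\varphi$ is odd. Finally, the attaching map of the top cell of $T^n$ has null-homotopic suspension. By the Puppe sequence, a nontrivial bundle over $S^n$ therefore has nontrivial pullback by $q$. Thus $\xi\oplus\C^\ell$ is nontrivial for $r+\ell\leq m$.
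\end{proof}

The integer $r$ is fixed from now on.

\section{Spin manifolds with prescribed positive bundles}\label{sec:blocks}

It is easy to prescribe the intersection form of a $4$-dimensional handlebody. To close it up without creating new spherical classes we use Gromov's relative hyperbolisation~\cite{Gromov}, as developed in \cite[\S\S1, 4c]{DJ} and~\cite{DJW}. For the cubical structure see~\cite[\S7]{CD}.

\begin{theorem}[Relative hyperbolisation]\label{thm:hyp}
Let $V$ be a compact, connected PL $4$-manifold with nonempty connected boundary $Y$. There is a compact, connected PL $4$-manifold $C$ with $\partial C=Y$ such that:
\begin{enumerate}
\item there is a map $C\to V$, covered by a map of stable tangent bundles, with both maps the identity over $Y$;
\item $C\cup_Y\operatorname{cone}(Y)$ is PL homeomorphic to a finite, nonpositively curved cube complex $\mathcal K$ in which the cone point is a vertex.
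\end{enumerate}
\end{theorem}

PL $4$-manifolds have essentially unique smoothings, so we regard $C$ as smooth. The next lemma is a variant of the asphericity theorem in~\cite{DJW}.

\begin{lemma}\label{lem:closing}
The closed manifold $X:=V\cup_YC$ retracts onto $V$, and it is spin if $V$ is. The image of $\pi_2(V)$ generates $\pi_2(X)$ over $\Z[\pi_1(X)]$.
\end{lemma}

\begin{proof}
The first sentence follows from Theorem~\ref{thm:hyp}(1). The universal cover $\widetilde{\mathcal K}$ is a CAT(0) cube complex. Replacing a small conical neighbourhood of each lift of the cone point by a copy of $V$, we obtain a connected covering space $X'$ of $X$.

Cover $\widetilde{\mathcal K}$ by the dual cells $D(v)$ of its vertices. Enumerate the vertices so that their edge-path distance from the first vertex is nondecreasing. Say that an edge at $v$ is \emph{descending} if its other end is closer to the first vertex. In a CAT(0) cube complex the descending edges at $v$ span a cube. Moreover, if $v'$ precedes $v$ and they lie in a common cube, then the smallest such cube contains a descending edge at $v$. It follows that, for every vertex $v$ but the first, $D(v)$ meets the union of the earlier cells in the union of the dual cells of the descending edges. This is a regular neighbourhood of a simplex in the link $\partial D(v)$, so it is contractible.

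Thus $X'$ is an increasing union of $4$-balls and copies of $V$, each of which meets the union of its predecessors in a contractible subcomplex. So $X'$ is homotopy equivalent to the wedge of these copies of $V$. Their second homotopy groups generate $\pi_2(X')=\pi_2(X)$ as a module.
\end{proof}

\begin{proposition}\label{prop:blocks}
Let $m$ and $n$ be as in Proposition~\ref{prop:bundle}. There are closed, connected, spin $4$-manifolds $X_0$ and $X_1$, each with disjoint framed loops $a_1,\dots,a_n,t$, and subsets $D^+,D^-\subseteq T^n\times S^1$, such that the following hold.
\begin{enumerate}
\item For some $j$ there is an orientation preserving diffeomorphism $X_0\cs jH\cong X_1\cs jH$ that respects the framed loops.
\item There are classes $a_1^*,\dots,a_n^*,t^*\in H^1(X_i;\Z)$ dual to the loops.
\item Each $X_i$ is admissible, with a Gram matrix whose value at $\chi$ depends only on $\rho(\chi):=(\chi(a_1),\dots,\chi(a_n),\chi(t))$. Write $\Lambda_i$ for the resulting family over $T^n\times S^1$. It has at least $r$ positive eigenvalues everywhere, with equality precisely on $D^+$. It has at least $r$ negative eigenvalues everywhere, with equality precisely on $D^-$.
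\item We have $T^n\times\{\sqrt{-1}\}\subseteq D^+\setminus D^-$ and $T^n\times\{1\}\subseteq D^-\setminus D^+$.
\item The negative bundles of $\Lambda_0$ and $\Lambda_1$ over $D^-$ are trivial, and so is the positive bundle of $\Lambda_0$ over $D^+$.
\item Let $E_1\to D^+$ be the positive bundle of $\Lambda_1$. For every map $\varphi\colon T^n\to D^+$ and every $0\leq\ell\leq m-r$, the bundle $\varphi^*E_1\oplus\C^\ell$ is trivial if and only if the $T^n$-component of $\varphi$ has even degree.
\end{enumerate}
\end{proposition}

\begin{proof}
\underline{Two matrices.} Choose an isomorphism $\xi\oplus\C^j\cong\C^{r+j}$ with $j\geq1$. It gives a continuous family of injective $(r+j)\times j$ matrices over $T^n$, with cokernel $\xi$. Injectivity and the isomorphism class of the cokernel persist under uniformly small perturbations. So we may assume that the entries are Laurent polynomials in $a_1,\dots,a_n$ with coefficients in $\Q(\sqrt{-1})$. After multiplying by a large integer, the coefficients lie in $\Z[\sqrt{-1}]$ and all singular values are at least $1$. Replace $\sqrt{-1}$ by the variable $t$ and multiply by $t-1$. We obtain a matrix $S$ over $\Z[a_1^{\pm1},\dots,a_n^{\pm1},t^{\pm1}]$ such that
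\[
S=0\ \text{ on } T^n\times\{1\},\qquad S^*S\geq I\ \text{ and }\ \coker S\cong\xi\ \text{ on } T^n\times\{\sqrt{-1}\}.
\]
Choose a closed arc $J$ in the open upper half of $S^1$, with $\sqrt{-1}$ in its interior, such that $S$ is injective on $T^n\times J$. Choose a positive integer $\kappa$ so large that the real function $u:=2\kappa(t+t^{-1})$ satisfies $|u|>1$ outside $J\cup\overline J$. Let $\iota$ be the matrix of the standard inclusion $\C^j\to\C^{r+j}$, and put $S':=\kappa(t+t^{-1})\iota$.

\underline{The manifolds.} Begin with a $4$-dimensional $1$-handlebody whose fundamental group is free on $a_1,\dots,a_n,t$. In its boundary take a split union of $r+2j$ zero-framed Hopf links, each in a ball. Let $\mathcal L$ consist of $r+j$ of them and let $\mathcal L'$ consist of the other $j$. Attaching $2$-handles would give hyperbolic pairs of spheres $(v_p,w_p)$ from $\mathcal L$ and $(v'_q,w'_q)$ from $\mathcal L'$.

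Before attaching, push a finger from a component of $\mathcal L'$ along an arc, and clasp it with a component of $\mathcal L$. This changes the equivariant intersection number of the corresponding spheres by $\pm g$, where the sign and the group element $g$ can be prescribed. It does not change the framed isotopy class of $\mathcal L$ alone or of $\mathcal L'$ alone. After finitely many such moves, we may attach the handles to obtain a manifold $V$ in which
\[
\lambda(v_p,v'_q)=\lambda(w_p,w'_q)=(S+S')_{pq},\qquad
\lambda(v_p,w'_q)=\lambda(w_p,v'_q)=(S-S')_{pq},
\]
once the fundamental group is abelianised. The spheres generate $\pi_2(V)$, and $V$ is spin since all the framings are zero.

Let $X\supseteq V$ be given by Lemma~\ref{lem:closing}. Each of the two families of spheres, on its own, consists of disjoint standard copies of $S^2\vee S^2$. Removing their neighbourhoods and capping with balls, we obtain
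\[
X\cong X_0'\cs(r+j)H\quad\text{from }\mathcal L,\qquad X\cong X_1\cs jH\quad\text{from }\mathcal L'.
\]
Put $X_0:=X_0'\cs rH$. Represent $a_1,\dots,a_n,t$ by disjoint framed loops that miss the neighbourhoods of all the spheres. Then (1) holds, and (2) follows from the retraction $X\to V$.

\underline{The forms.} By Lemma~\ref{lem:closing}, the spheres generate $\pi_2(X)$. Evaluate their Gram matrix at a character, and pass to the vectors $(v_p\pm w_p)/\sqrt2$ and $(v'_q\pm w'_q)/\sqrt2$. The result is
\[
\begin{pmatrix}I_{r+j}&2S\\2S^*&I_j\end{pmatrix}\oplus
\begin{pmatrix}-I_{r+j}&u\iota\\u\iota^*&-I_j\end{pmatrix}.
\]
The module $\pi_2(X_1)$ is the orthogonal complement of the primed spheres, so it is generated by the orthogonal projections of the unprimed spheres. The same holds for $\pi_2(X_0')$ with the roles reversed. Their Gram matrices are therefore the Schur complements of the matrix above. Up to a constant change of basis,
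\begin{align*}
\Lambda_0&=I_r\oplus(I_j-4S^*S)\oplus(u^2-1)I_j\oplus -I_r,\\
\Lambda_1&=(I_{r+j}-4SS^*)\oplus(u^2-1)I_j\oplus -I_r.
\end{align*}
The eigenvalues of $SS^*$ are those of $S^*S$ together with $r$ zeros. Hence (3) and (4) hold with
\[
D^+=\{4S^*S\geq I,\ |u|\leq1\},\qquad D^-=\{4S^*S\leq I,\ |u|\geq1\}.
\]
The bundles in (5) are given by the constant blocks $\pm I_r$.

Finally, $E_1=\ker S^*\cong\coker S$. A map $T^n\to D^+$ has image in $T^n\times J$ or in $T^n\times\overline J$. Over $T^n\times J$, the bundle $\coker S$ is isomorphic to the pullback of $\xi$. Since $S$ has real coefficients, over $T^n\times\overline J$ it is the pullback of $\overline\xi$ by projection to $T^n$ followed by complex conjugation. Thus (6) follows from Proposition~\ref{prop:bundle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Proposition~\ref{prop:blocks} with $m\geq r+k$. The distance is finite by (1). By (3), (5) and \eqref{eq:stab}, the positive bundle of $X_0\cs kH$ is trivial, for either orientation. By (2), the map $\rho\colon\T(X_1)\to T^n\times S^1$ has a section, which by (4) sends $T^n\times\{\sqrt{-1}\}$ into $Z(X_1)$. By (6), the restriction of $E(X_1\cs kH)$ to this torus is nontrivial. Lemma~\ref{lem:invariance} now rules out a homotopy equivalence of either degree.
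\end{proof}

\section{A stable diffeomorphism between loop exteriors}\label{sec:exteriors}

We now construct a manifold with a framed loop for which twisting the framing has, stably, the same effect as adding a $K3$ summand.

\begin{proposition}\label{prop:R}
There is a closed, connected, nonorientable $4$-manifold $R$, with $w_2(R)=0$ and with a framed loop $\gamma$, such that the following hold.
\begin{enumerate}
\item The group $\pi_1(R)\cong\Z^2$ has a basis $\gamma,\delta$ with $\delta$ orientation reversing.
\item Every $\Pin^+$ structure $s$ on $R$ satisfies $[R,s]=s(\gamma)[K3]$.
\item For some $j$ there is a diffeomorphism $F\colon R\cs(11+j)H\to R\cs K3\cs jH$ with $F\circ\gamma^\tau=\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be the mapping torus of $A=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ acting on $T^2$, and put $R_0:=S^1\times Y$. Let $c\colon R_0\to S^1\times S^1$ be the product of the identity and the bundle projection. Let $\gamma$ be $S^1\times\{\mathrm{pt}\}$ with a product framing. After a small homotopy of the bundle projection, we may assume that $c\circ\gamma(\theta,v)=(\theta,1)$.

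The tangent bundle of $Y$ is pulled back from the base circle and $\det A=-1$. So $Y$ has a $B$-structure whose map to $T^2$ is the projection to $\{1\}\times S^1$. Fix one. Its products with the Lie and the bounding spin structures on $S^1$ give $B$-structures $\s_1$ and $\s_0$ on $R_0$, respectively, both with underlying map $c$. They differ by a class pulled back from $H^1(T^2;\Z/2)$.

Any $\Pin^+$ structure or $B$-structure as above restricts on a $2$-torus fibre of $Y$ to an $A$-invariant structure. The Lie structure is invariant, and it is the only invariant one since $A-I$ is invertible modulo $2$. So Lemma~\ref{lem:torusbundle}, applied to the $T^3$-bundle $R_0$, gives
\begin{equation}\label{eq:R0}
[R_0,s]=s(\gamma)[K3]\in\Omega_4^{\Pin^+}
\end{equation}
for every $s$. In $\Omega_1^{\Spin}(S^1)\cong\Z\oplus\Z/2$ we have
\[
[S^1_{\mathrm{Lie}},\mathrm{id}]-[S^1_{\mathrm{bounding}},\mathrm{id}]=[S^1_{\mathrm{Lie}},\mathrm{constant}].
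\]
Multiply by $Y$ and apply Lemma~\ref{lem:torusbundle} to the right-hand side, to obtain
\begin{equation}\label{eq:difference}
[R_0,\s_1]-[R_0,\s_0]=[K3]\in\Omega_4(B).
\end{equation}

Perform surgery on two loops disjoint from $\gamma$ that generate $\ker(c_*\colon\pi_1(R_0)\to\Z^2)$, with framings chosen so that $\s_1$ extends over the trace. Call the result $R$. It satisfies (1). Since $c$ extends over the trace, so does $\s_0$. We obtain normal $1$-smoothings $\s_0$ and $\s_1$ of $R$ that satisfy \eqref{eq:difference}. The trace is $\Pin^+$ and $H^1(R;\Z/2)$ is pulled back from $T^2$, so every $\Pin^+$ structure on $R$ extends over the trace. Thus (2) follows from \eqref{eq:R0}.

Now compare $(R\cs11H,\s_1)$, with the framed loop $\gamma^\tau$, to $(R\cs K3,\s_0)$, with the framed loop $\gamma$. The two $B$-structures induced on $S^1\times D^3$ agree: they have the same map to $T^2$ and the same orientation, and both carry the bounding spin structure. Let $W_0$ and $W_1$ be the two loop exteriors. They inherit normal $1$-smoothings and have equal Euler characteristics. The boundary identification $f:=\gamma\circ(\gamma^\tau)^{-1}$ is compatible with the $B$-structures. Since this compatibility extends over $S^1\times D^3$, we have
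\[
[W_0\cup_f-W_1]=[R,\s_1]-[R,\s_0]-[K3]=0\in\Omega_4(B).
\]
By Theorem~\ref{thm:kreck}, $f$ extends to a diffeomorphism $W_0\cs jH\to W_1\cs jH$. Gluing the loop neighbourhoods back in gives (3).
\end{proof}

We write $\wh N$ for the orientation double cover of a manifold $N$, with its canonical orientation. The group $\pi_1(\wh R)$ is free abelian on $\gamma$ and $\wh\delta:=\delta^2$. Its group ring is noetherian, so $\wh R$ is admissible. Identify the characters of this group that are trivial on $\gamma$ with $S^1$, by evaluation at $\wh\delta$. Let $b$ be the least number of positive eigenvalues of a Gram matrix for $\wh R$ on this circle, and let $D_R\subseteq S^1$ be the closed set where it is attained. Each component of $D_R$ is a point, an arc or the whole circle. So the positive bundle is trivial over each component. Note that $b$, like $r$, is an absolute constant.

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proof}

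Fix $k\geq1$. Choose $m\equiv r\bmod4$ with
\begin{equation}\label{eq:m}
m\geq 4r+b+22+2k,
\end{equation}
and let $X_0$ and $X_1$ be given by Proposition~\ref{prop:blocks}. We first build the manifold $M$, and then prove three lemmas about it.

Let $P$ be the mapping torus of $\operatorname{diag}(-1,1,1)$ acting on $T^3$, that is, the product of a Klein bottle and a torus. Let $\gamma,\alpha_1,\alpha_2$ be disjoint straight loops in a fibre, in the three coordinate directions, with translation-invariant framings. They have infinite order in $\pi_1(P)$ and are independent in $H_1(P;\Z/2)$, while $2\gamma=0$ in $H_1(P;\Z)$. Also $w_2(P)=0$. For $i=0,1$, let $G_i$ be the circle sum of a copy $P_i$ of $P$ with $X_i$, along the two pairs $(\alpha_1,a_1)$ and $(\alpha_2,a_2)$. It retains the framed loop $\gamma$.

Let $S^1$ act on $S^3$ by rotation about a great circle. Choose three disjoint, equivariant, orientation preserving embeddings $D^3\to S^3$. They determine three framed loops in $S^1\times S^3$. Given manifolds $N_1,N_2,N_3$, each with a distinguished framed loop, write $\Sigma(N_1,N_2,N_3)$ for their circle sum with $S^1\times S^3$ along these three loops. Write $N^\tau$ for $N$ with its distinguished loop twisted. Using the loops called $\gamma$, define
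\[
M:=\Sigma(R,G_0,G_1^\tau).
\]
This is a closed, connected, nonorientable $4$-manifold. It is a circle sum of the six pieces $S^1\times S^3$, $R$, $P_0$, $P_1$, $X_0$ and $X_1$.

\begin{lemma}\label{lem:finite}
The manifolds $M\cs11H$ and $M\cs K3$ are homeomorphic, and their stabilisation distance is finite.
\end{lemma}

\begin{proof}
The first assertion is Kreck's observation~\cite{Kreck84}. By Freedman's classification~\cite{Freedman}, $K3$ is homeomorphic to $\mathcal E\cs\mathcal E\cs3H$, where $\mathcal E$ is the $-E_8$ manifold, and $\mathcal E\cs-\mathcal E$ is homeomorphic to $8H$. In a connected sum with the nonorientable manifold $M$, the orientation of a summand is immaterial.

For the second assertion we use two symmetries of $\Sigma$. By the disc theorem, any permutation of the three embeddings $D^3\to S^3$ is realised by a diffeomorphism of $S^3$. So $\Sigma$ is symmetric in its arguments. Also, the diffeomorphism $(\theta,x)\mapsto(\theta,\theta\cdot x)$ of $S^1\times S^3$ twists all three framed loops at once. Therefore
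\[
M\cong\Sigma(R^\tau,G_0^\tau,G_1)\cong\Sigma(R^\tau,G_1,G_0^\tau).
\]
By Proposition~\ref{prop:blocks}(1), $G_0$ and $G_1$ are stably diffeomorphic by a map that respects $\gamma$. By Proposition~\ref{prop:R}(3), the same is true of $R^\tau\cs11H$ and $R\cs K3$. So $M\cs11H$ is at finite distance from $\Sigma(R\cs K3,G_0,G_1^\tau)=M\cs K3$.
\end{proof}

For a $\Pin^+$ structure $s$ on $M$, let $z\in\Z/2$ be its common value on the three loops in $S^1\times S^3$. Let $x_1,x_2$ be its values on $\alpha_1,\alpha_2\subseteq P_0$, and let $y_1,y_2$ be its values on $\alpha_1,\alpha_2\subseteq P_1$.

\begin{lemma}\label{lem:eta}
There are $\Pin^+$ structures on $M$ with any prescribed values of $z,x_1,x_2,y_1,y_2$. Every $\Pin^+$ structure satisfies
\[
[M,s]=\big(z+zx_1x_2+(z+1)y_1y_2\big)[K3].
\]
\end{lemma}

\begin{proof}
Each piece is $\Pin^+$. In each piece other than $S^1\times S^3$ the gluing loops are independent in mod $2$ homology, so their values can be prescribed. In $S^1\times S^3$ both values of $z$ occur. Existence follows from Lemma~\ref{lem:pinsum}.

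By the same lemma, the bordism class is the sum of the classes of the pieces. The piece $S^1\times S^3$ contributes zero. The spin manifolds $X_0$ and $X_1$ have equal signatures, so their contributions cancel. The piece $R$ contributes $z[K3]$ by Proposition~\ref{prop:R}(2). Lemma~\ref{lem:torusbundle} gives $[P,s]=s(\gamma)s(\alpha_1)s(\alpha_2)[K3]$. Finally, $s(\gamma)=z$ on $P_0$, whereas $s(\gamma)=z+1$ on $P_1$ because of the twist.
\end{proof}

The polynomial in Lemma~\ref{lem:eta} changes by $1$ if we exchange $x$ with $y$ and replace $z$ by $z+1$. We now use the positive bundle to tell the $x$ variables from the $y$ variables.

\begin{definition}
Let $N$ be closed, connected, oriented and admissible. An $n$-tuple $(h_1,\dots,h_n)$ in $H^1(N;\Z)$ and a character $\chi\in\T(N)$ determine a map
\[
T^n\to\T(N),\qquad(\theta_1,\dots,\theta_n)\mapsto\chi\cdot\theta_1^{h_1(-)}\cdots\theta_n^{h_n(-)}.
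\]
The tuple is \emph{essential} if, for some $\chi$, this map has image in $Z(N)$ and pulls $E(N)$ back to a nontrivial bundle. A class $h\in H^1(N;\Z)$ is \emph{inert} if adding $h$ to any one entry of any essential tuple gives an essential tuple.

If $N$ is closed, connected and nonorientable, and $\wh N$ is admissible, let $\mathcal I(N)\subseteq H^1(N;\Z)$ be the set of classes whose pullback to $\wh N$ is inert.
\end{definition}

A diffeomorphism lifts to an orientation preserving diffeomorphism of orientation covers. By Lemma~\ref{lem:invariance}, it therefore preserves $\mathcal I$.

\begin{lemma}\label{lem:inert}
Let $L$ be a closed, simply connected $4$-manifold with $b_2(L)=22+2k$. Then $\mathcal I(M\cs L)$ is defined, and is a subgroup of $H^1(M\cs L;\Z)=H^1(M;\Z)$. Its elements take even values on $\alpha_1,\alpha_2\subseteq P_1$. Evaluation on $\alpha_1,\alpha_2\subseteq P_0$ maps it onto $\Z^2$.
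\end{lemma}

\begin{proof}
The orientation cover of $M\cs L$ is $N:=\wh M\cs L\cs-L$. The manifold $\wh M$ is a circle sum of
\[
X_0,\quad -X_0,\quad X_1,\quad -X_1,\quad \wh R,
\]
two copies of $\wh P=T^4$, and two copies of $S^1\times S^3$. All gluing loops have infinite order, and the last four pieces have $\pi_2=0$. By Lemma~\ref{lem:gramsum}, $N$ is admissible. It has a Gram matrix that is the block sum of $\Lambda_0$, $-\Lambda_0$, $\Lambda_1$, $-\Lambda_1$, a Gram matrix for $\wh R$, and a constant matrix with $22+2k$ positive eigenvalues.

The two lifts of $\gamma$ are homologous in $\wh R$, and are negatives of each other in $H_1(\wh P_0)$. So they are torsion in $H_1(N)$, and every $\chi\in\T(N)$ is trivial on them. Let $\rho_i^\pm\colon\T(N)\to T^n\times S^1$ be the map $\rho$ of the piece $\pm X_i$. The classes $t^*$ on the four pieces $\pm X_i$ vanish on all gluing loops, and so does the class on $\wh R$ dual to $\wh\delta$. Each of these five classes thus extends to $N$, restricting to zero on the other pieces. Hence the values of a character on $\wh\delta$ and on the four copies of $t$ can be prescribed independently. By Proposition~\ref{prop:blocks}(4), the numbers of positive eigenvalues of the blocks can be minimised simultaneously. It follows that
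\[
Z(N)=\{\chi\mid \rho_i^+(\chi)\in D^+\text{ and }\rho_i^-(\chi)\in D^-\text{ for }i=0,1,\text{ and }\chi(\wh\delta)\in D_R\}.
\]
By Proposition~\ref{prop:blocks}(5), over each component of $Z(N)$ we have
\begin{equation}\label{eq:EN}
E(N)\cong(\rho_1^+)^*E_1\oplus\C^{3r+b+22+2k}.
\end{equation}

Let $\mathcal H\subseteq H^1(N;\Z)$ be the subgroup of classes that vanish on the four copies of $t$ and, if $D_R\neq S^1$, also on $\wh\delta$. In the rest of the proof $a_1,\dots,a_n$ denote the loops in the piece $+X_1$. We claim that $(h_1,\dots,h_n)$ is essential if and only if
\begin{equation}\label{eq:essential}
h_1,\dots,h_n\in\mathcal H\qquad\text{and}\qquad\det\big(h_p(a_q)\big)\text{ is odd.}
\end{equation}
Indeed, by Proposition~\ref{prop:blocks}(4), evaluation at each copy of $t$ omits some value on $Z(N)$. The same holds for $\wh\delta$ if $D_R\neq S^1$. So if a map associated to the tuple has image in $Z(N)$, then every $h_p$ lies in $\mathcal H$. Conversely, suppose that every $h_p$ lies in $\mathcal H$. Choose $\chi$ with $\chi(t)=\sqrt{-1}$ on the pieces $+X_i$, with $\chi(t)=1$ on the pieces $-X_i$, and with $\chi(\wh\delta)\in D_R$. The associated map then has image in $Z(N)$. For any associated map, the $T^n$-component of its composite with $\rho_1^+$ has degree $\det(h_p(a_q))$. The claim now follows from \eqref{eq:m}, \eqref{eq:EN} and Proposition~\ref{prop:blocks}(6).

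For $i=0,1$ and $1\leq p\leq n$, choose $g_{i,p}\in H^1(M;\Z)$ with the following restrictions. On $X_i$ it is $a_p^*$. If $p\leq2$, then on $P_i$ it is the class dual to $\alpha_p$ coming from the torus factor. On all remaining pieces it is zero. These restrictions agree on each pair of gluing loops, so $g_{i,p}$ exists. Its pullback $\wh g_{i,p}$ lies in $\mathcal H$.

By \eqref{eq:essential}, the tuple $(\wh g_{1,1},\dots,\wh g_{1,n})$ is essential. Adding $h$ to its $p$th entry changes the determinant to $1+h(a_p)$. So an inert class lies in $\mathcal H$ and is even on every $a_p$. The converse is immediate from \eqref{eq:essential}. The inert classes therefore form a subgroup, and so does $\mathcal I(M\cs L)$. Its elements are even on $\alpha_1,\alpha_2\subseteq P_1$, since these are glued to $a_1,a_2\subseteq X_1$. It contains $g_{0,1}$ and $g_{0,2}$, which proves the last assertion.
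\end{proof}

We restate the main theorem and complete its proof.

\begin{theorem}
For every $k\geq 1$ there are closed, connected, nonorientable $4$-manifolds $M_0$ and $M_1$ that are homeomorphic and satisfy $d(M_0,M_1)=k$.
\end{theorem}

\begin{proof}
Let $L$ be either $(11+k)H$ or $K3\cs kH$. The $\Pin^+$ structures on $M\cs L$ correspond to those on $M$. The group $\mathcal I(M\cs L)$ acts on this finite set through reduction modulo $2$. Consider the bordism class as a function on an orbit.

The value $z$ is constant on each orbit, since $\gamma$ is torsion in $H_1(M;\Z)$. By Lemma~\ref{lem:inert}, the values $y_1$ and $y_2$ are also constant, while $(x_1,x_2)$ takes each of its four values equally often. By Lemma~\ref{lem:eta}, the bordism class is constant on every orbit with $z=0$. There are orbits with $z=1$, and on each of them the bordism class is
\[
(1+x_1x_2)[K3]\quad\text{if }L=(11+k)H,\qquad\qquad x_1x_2[K3]\quad\text{if }L=K3\cs kH.
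\]
Recall that $[K3]\neq0$. So on every orbit where the bordism class is not constant, exactly one quarter of the structures are null-bordant in the first case, and exactly three quarters are null-bordant in the second. A diffeomorphism would induce a bijection of $\Pin^+$ structures preserving both orbits and bordism classes. Hence $M\cs(11+k)H$ and $M\cs K3\cs kH$ are not diffeomorphic.

Together with Lemma~\ref{lem:finite}, this shows that $\Delta:=d(M\cs11H,M\cs K3)$ satisfies $k<\Delta<\infty$. The manifolds
\[
M_0:=M\cs(11+\Delta-k)H,\qquad M_1:=M\cs K3\cs(\Delta-k)H
\]
are homeomorphic, and their distance is exactly $k$.
\end{proof}

\begin{remark}
The manifolds $M_0$ and $M_1$ become diffeomorphic after connected sum with a single $\CP^2$. Indeed, both $K3\cs\CP^2$ and $11H\cs\CP^2$ are connected sums of $23$ copies of $\pm\CP^2$; see~\cite{Moishezon} for the former. The signs are immaterial after summing with $M$. Thus one twisted stabilisation can suffice for a pair that needs arbitrarily many untwisted ones.
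\end{remark}

\end{document}
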